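# Convergence of the vectorial Allen–Cahn equation with the quartic multi-well potential to a quantized Brakke flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that bounded-energy, simplex-valued solutions of the vectorial Allen–Cahn equation with the standard quartic $N$-well potential converge to a multiphase Brakke flow. The result holds in every dimension and for all time, with no energy-convergence assumption. The discrepancy vanishes, the limit density is a sum of surface tensions, and the phases move with the mean curvature vector. The proof covers an infinite-dimensional class of fixed potentials and allows unequal surface tensions.

## 1. Introduction

Consider the limit $\varepsilon\to0$ of
$$\partial_tu=\Delta u-\varepsilon^{-2}DW(u).\tag{1}$$
For a scalar double well, Ilmanen [I] proved convergence to a Brakke flow, and Tonegawa [To] proved that the flow is integral. Hutchinson and Tonegawa [HT] treated critical points. These proofs rest on Modica's gradient bound [M], which fails for general systems. Ilmanen raised the problem for systems in [I, §13, Question 5].

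### Previous results

- Bronsard and Reitich [BR] derived the limit formally. Laux and Simon [LS], Takasao [Ta] and Steinke [St] proved convergence *assuming* that the energies converge to the surface energy of the limit partition.
- Fischer and Marveggio [FM] proved convergence in dimensions 2 and 3 while a strong solution exists. Their hypotheses exclude $C^2$ potentials with nondegenerate wells.
- Laux and Takasao [LT] proved the first unconditional global result, for a specially designed $\varepsilon$-dependent potential. Its coupling term has size $\varepsilon^{-\alpha}$ with $\alpha<1$, while the double wells have size $\varepsilon^{-1}$. The surface tensions are equal, and the initial data satisfy discrepancy and density bounds. Their theorem gives a rectifiable Brakke flow.
- For fixed potentials in the plane, Bethuel [B] (elliptic case) and Dai, Fu, Wang and Wang [DFWW] (parabolic case) proved rectifiability. Their limits may carry tangential energy, which changes the law of motion. For some potentials this energy does occur [B, BLO].

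### Setting

Fix $n\ge2$, $N\ge3$ and weights $a_1,\dots,a_N>0$. Let $\mathbb A=\{u\in\mathbb R^N:\sum u_i=1\}$. Let $\Sigma=\{u\in\mathbb A:u_i\ge0\ \forall i\}$ be the Gibbs simplex, with vertices $p_1,\dots,p_N$.

Norms in the target, and the gradient $DW$ along $\mathbb A$, refer to $\langle u,v\rangle=\sum a_iu_iv_i$. An isometry $\mathbb A\to\mathbb R^{N-1}$ turns (1) into the usual Euclidean system. Put
$$h(s)=s(1-s),\qquad F=\tfrac12h^2,\qquad W_0(u)=\sum_ia_iF(u_i),\qquad P(u)=\sum_{i<j<k}u_iu_ju_k .$$

Call $W\in C^\infty(\mathbb A)$ **admissible** if

- **(W1)** $R:=W-W_0\ge0$ on $\Sigma$, and $W(p_k)=0$ for all $k$;
- **(W2)** $f_i(u):=F'(u_i)-(DW(u))_i\ge0$ on $\Sigma$ for all $i$.

Since $\sum_i(DW)_i=0$, Newton's identity gives
$$\sum_if_i=1-3\sum_iu_i^2+2\sum_iu_i^3=6P.\tag{2}$$
For $W=W_0$, the product $a_if_i$ is the Lagrange multiplier of the constraint $\sum u_i=1$ and does not depend on $i$. Hence $f_i=6P/(a_i\sum_ja_j^{-1})$, and **$W_0$ is admissible**. This is a standard multiphase potential [BL, BDPM]. With equal weights, (1) is system (4.1) of [Ta].

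The potential $W_0+P^2R_0$ is also admissible for every smooth $R_0\ge0$ that is small in $C^1(\Sigma)$.

The surface tensions are $\sigma_{ij}=(a_i+a_j)/6$. For $N=3$ they range over all triples satisfying the strict triangle inequalities.

For a scalar function $w$ and a solution $u$, write
$$e[w]=\frac\varepsilon2|\nabla w|^2+\frac{F(w)}\varepsilon,\qquad \xi[w]=\frac\varepsilon2|\nabla w|^2-\frac{F(w)}\varepsilon,\qquad e_\varepsilon=\frac\varepsilon2|\nabla u|^2+\frac{W(u)}\varepsilon .$$
Let $\Omega$ be an open subset of $\mathbb R^n$ or a flat torus, let $0<T\le\infty$, and let $\Omega_T=\Omega\times(0,T)$.

**Theorem.** *Let $W$ be admissible. Let $u^\varepsilon:\Omega\times[0,T)\to\Sigma$ be smooth solutions of (1) with $\varepsilon\to0$ and $\sup_{\varepsilon,t}\int_\Omega e_\varepsilon\,dx\le\mathcal E<\infty$. Along a subsequence the following hold.*

1. ***Compactness.*** *For every $t$, $e_\varepsilon(\cdot,t)\,dx\rightharpoonup\mu_t$. Also $u_i^\varepsilon\to\chi_i$ in $C_{\rm loc}([0,T);L^1_{\rm loc})$, where the $\chi_i(\cdot,t)$ are the indicator functions of a partition and $\sum_i\frac{a_i}6|\nabla\chi_i(\cdot,t)|\le\mu_t$.*

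2. ***Equipartition.***
$$\mathcal D_\varepsilon:=\frac{(P+R)(u^\varepsilon)}\varepsilon+\sum_i|\xi[u_i^\varepsilon]|\to0\quad\text{in }L^1_{\rm loc}(\Omega_T).$$

3. ***Brakke flow.*** *For a.e. $t$, $\mu_t=\theta\,\mathcal H^{n-1}\llcorner\Gamma_t$ is rectifiable and has a generalized mean curvature vector $H\perp\Gamma_t$. We have $H\in L^2_{\rm loc}(\mu_t\,dt)$. For $0\le t_1<t_2<T$ and $0\le\phi\in C^1_c(\Omega\times[0,T))$,*
$$\int\phi\,d\mu_t\Big|_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int\big(\partial_t\phi+\nabla\phi\cdot H-\phi|H|^2\big)\,d\mu_t\,dt .$$

4. ***Quantization.*** *For a.e. $t$ and $\mu_t$-a.e. $x$,*
$$\theta(x,t)=\sigma_{i_0i_1}+\sigma_{i_1i_2}+\dots+\sigma_{i_{m-1}i_m}.$$
*Here $m\ge1$, consecutive indices differ, and $i_0,i_m$ are the (possibly equal) phases on the two sides of $\Gamma_t$ at $x$. In particular, if all weights are equal, $\mu_t/\sigma_{12}$ is an integral Brakke flow.*

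5. ***Motion of the phases.*** *$\partial_t\chi_i+H\cdot\nabla\chi_i=0$ as measures on $\Omega_T$.*

Two special cases deserve mention.

**The Cauchy problem.** On the face $\{u_i=0\}$ we have $-(DW)_i=f_i\ge0$, so $\Sigma$ is an invariant region. On a torus the energy decreases. The theorem therefore applies there, with $T=\infty$, to all smooth $\Sigma$-valued initial data of bounded energy. Examples are the $\varepsilon$-mollifications of any partition of finite perimeter.

**Critical points.** For time-independent solutions the proof gives $H=0$. Thus, in every dimension, $\Sigma$-valued critical points of bounded energy converge along a subsequence to a stationary rectifiable varifold with quantized density.

### What is new

To my knowledge, this is the first unconditional convergence theorem to multiphase Brakke flow for a fixed, coupled multi-well potential. It is new even for $n=2$, $N=3$. Compared with [LT], the coupling has full strength, the surface tensions may differ, the data need no discrepancy or density bound, and the limit is quantized.

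Some hypothesis on $W$ is necessary, since equipartition fails for the examples in [B, BLO]. I do not treat non-additive surface tensions, and I do not claim multiplicity one.

### Method

The starting point is an idea used by Deckelnick, Elliott and Styles [DES] for an inverse conductivity problem. They relax a partition to a map into the Gibbs simplex whose energy is a sum of scalar energies. They then apply scalar theory to one phase at a time [DES, Theorem 6.1].

We apply this splitting to the equation itself. With $L=\varepsilon^2(\partial_t-\Delta)$, system (1) reads
$$Lu_i+F'(u_i)=f_i(u)\ge0 .\tag{3}$$
So each phase is a *supersolution* of the scalar equation.

The main new step (§3) is a reflection argument. It shows that the stress tensor of a supersolution is nonnegative on average and controls the source term. Comparison with scalar solutions (§4) shows that the limit energy is singular, which forces the limit stress to have a kernel. Together these facts eliminate the coupling (§5). No monotonicity formula for the system is needed.

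## 2. Preliminaries

We usually omit the superscript $\varepsilon$. Constants may depend on $n$, $W$ and the weights.

### The potential

Let $d(u)=\min_k|u-p_k|$. On $\Sigma$, (2) gives $0\le f_i\le6P\le Cd^2$. Since $F''(0)=F''(1)=1$, it follows that
$$DW(u)=u-p_k+O(d^2)\ \text{ near }p_k,\qquad cd^2\le W\le Cd^2.\tag{4}$$
The zero set of $P$ in $\Sigma$ is the union of the edges. Both $W$ and $W_0$ are admissible, so $|DR|\le CP$, and $R$ vanishes on the edges. Thus $(P+R)/d^{3/2}$ extends continuously to $\Sigma$ and vanishes on $\{P=0\}$. By compactness, for every $\delta>0$,
$$P+R\le\delta\,d^{3/2}+C_\delta P^4\quad\text{on }\Sigma.\tag{5}$$

### Balance laws and compactness

On each compact subset of $\Omega_T$, interior parabolic estimates give, for small $\varepsilon$,
$$\varepsilon|\nabla u|+\varepsilon^2|\nabla^2u|+\varepsilon^2|\partial_tu|\le C_0.\tag{6}$$

For scalar $w$, let $S[w]=e[w]I-\varepsilon\nabla w\otimes\nabla w$. Then
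$$\operatorname{div}S[w]=\big(-\varepsilon\Delta w+F'(w)/\varepsilon\big)\nabla w .$$
For the system, define
$$M_\varepsilon=\varepsilon\sum_ia_i\nabla u_i\otimes\nabla u_i,\qquad J_\varepsilon=-\varepsilon\sum_ia_i\,\partial_tu_i\nabla u_i,$$
$$S_\varepsilon=e_\varepsilon I-M_\varepsilon=\sum_ia_iS[u_i]+\frac R\varepsilon I .$$
Direct computation and Cauchy–Schwarz give
$$\operatorname{div}S_\varepsilon=J_\varepsilon,\qquad\partial_te_\varepsilon+\operatorname{div}J_\varepsilon=-\varepsilon|\partial_tu|^2,\tag{7}$$
$$|J_\varepsilon\cdot X|^2\le\varepsilon|\partial_tu|^2\,(X\cdot M_\varepsilon X),\qquad 0\le M_\varepsilon\le2e_\varepsilon I,\tag{8}$$
$$\operatorname{tr}M_\varepsilon=e_\varepsilon+\sum_ia_i\xi[u_i]-R/\varepsilon.\tag{9}$$

Consequently, for $\phi\in C_c^\infty(\Omega)$,
$$\frac d{dt}\int\phi^2e_\varepsilon+\frac12\int\phi^2\varepsilon|\partial_tu|^2\le4\mathcal E\|\nabla\phi\|_\infty^2 .$$
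So $\varepsilon|\partial_tu|^2$ is bounded in $L^1_{\rm loc}(\Omega\times[0,T))$. Helly's theorem, applied to countably many $\phi$, gives a subsequence with $e_\varepsilon(\cdot,t)dx\rightharpoonup\mu_t$ for all $t$. Put $\mu=\mu_t\,dt$.

Let $\Phi(s)=s^2/2-s^3/3$, so that $\Phi'=h$ and $\Phi(1)=1/6$. Then
$$|\nabla\Phi(u_i)|\le e[u_i],\qquad|\partial_t\Phi(u_i)|\le(\varepsilon|\partial_tu_i|^2)^{1/2}(2e[u_i])^{1/2}.\tag{10}$$
Thus $\Phi(u_i)$ is locally bounded in $BV$ in space, and locally uniformly $\frac12$-Hölder in time with values in $L^1_{\rm loc}$. Together with $\int F(u_i)\le C\varepsilon$, the Arzelà–Ascoli theorem proves **part 1**.

For continuous $0\le\phi\le1$ supported in a fixed compact set, (10) also gives $\int\phi\,d|\nabla_{x,t}\chi_i|\le C(\int\phi\,d\mu)^{1/2}$. Hence
$$|\nabla_{x,t}\chi_i|\ll\mu.\tag{11}$$

Passing to a further subsequence, we have as measures on $\Omega_T$
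$$M_\varepsilon\rightharpoonup M\mu,\qquad J_\varepsilon\rightharpoonup H\mu,\qquad\varepsilon^{-1}P(u)^4\rightharpoonup\omega\mu .$$
Here $M\ge0$ and $\omega\ge0$ are bounded, and $H\in L^2_{\rm loc}(\mu)$ up to $t=0$, by (4) and (8). By (7), for a.e. $t$,
$$\operatorname{div}\big((I-M)\mu_t\big)=H\mu_t.\tag{12}$$

### Two estimates

The first estimate says that little energy lies near the wells. We set $e_\varepsilon d^{-1/2}=0$ where $d(u)=0$. At such points $e_\varepsilon=0$, because every $u_i$ has an extremum there.

**Lemma 1.** *There is a constant $C_1$ such that, for all $0\le\phi\in C_c^\infty(\Omega_T)$,*
$$\limsup_{\varepsilon\to0}\iint\phi\,e_\varepsilon\,d(u)^{-1/2}\le C_1\int\phi\,d\mu .$$

*Proof.* By (4), choose $\delta_0$ so that the balls $B_{2\delta_0}(p_k)$ are disjoint and $\langle DW,u-p_k\rangle\ge d^2/2$ on their intersections with $\Sigma$. Take a smooth cutoff $\zeta\ge0$ equal to $1$ on $[0,\delta_0]$ and supported in $[0,2\delta_0)$. For $0<\gamma<1$, set
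$$V(u)=\zeta(d)(d^2+\gamma)^{-1/4}(u-p_k)$$
on these balls, and $V=0$ elsewhere. Testing (1) with $\varepsilon\phi V(u)$ gives
$$\iint\phi\Big(\varepsilon\sum_l\langle DV\,\partial_lu,\partial_lu\rangle+\frac{\langle DW,V\rangle}\varepsilon\Big)=-\varepsilon\iint\Big(\phi\langle\partial_tu,V\rangle+\sum_l\partial_l\phi\langle\partial_lu,V\rangle\Big).$$
The right side is $O(\sqrt\varepsilon)$, uniformly in $\gamma$.

Where $d\le\delta_0$ we have $DV\ge\frac12(d^2+\gamma)^{-1/4}I$. There the bracket on the left is at least $c\,e_\varepsilon(d^2+\gamma)^{-1/4}$. Where $d>\delta_0$, the bracket is at least $-Ce_\varepsilon$, and $d^{-1/2}\le C$. Let $\gamma\to0$ and then $\varepsilon\to0$. ∎

The second estimate is a stable form of Modica's bound.

**Lemma 2.** *Let $0\le w\le1$ be smooth with $Lw+F'(w)=f$. Put $Q=\varepsilon|\nabla w|-h(w)$. Then $\xi[w]^+\le Q^+|\nabla w|$, and*
$$LQ+\tfrac12Q\le\varepsilon|\nabla f|+|f|\quad\text{on }\{Q>0\}.$$

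*Proof.* Let $g=\varepsilon|\nabla w|$. The first claim follows from $\xi[w]=Q(g+h)/(2\varepsilon)$.

On $\{Q>0\}$ the function $g$ is smooth. Using $F'=hh'$ and $F''=h'^2-2h$, we get
$$Lg\le-(h'^2-2h)g+\varepsilon|\nabla f|,\qquad L(h(w))=h'f-h'^2h+2g^2 .$$
Hence $LQ\le-(h'^2+2g)Q+\varepsilon|\nabla f|+|f|$. Finally, $h'^2+2g\ge h'^2+2h=1-2h\ge\frac12$. ∎

## 3. The reflection inequality

Write $x=(y,z)\in\mathbb R^{n-1}\times\mathbb R$ and $Z_r=\{|y|<r,\ |z|<r\}$. The $zz$-entry of the scalar stress is
$$S_{zz}[w]=\frac\varepsilon2|\nabla_yw|^2-\frac\varepsilon2w_z^2+\frac{F(w)}\varepsilon .$$

**Proposition 3.** *Let $w,f,g$ be smooth on $\overline{Z_{2r}}$, with*
$$-\varepsilon^2\Delta w+F'(w)=f+g,\qquad0\le w\le1,\qquad f\ge0,\qquad f+\varepsilon|\nabla f|+|g|\le A .$$
*Let $0\le\phi\in C_c^\infty(Z_r)$ and $\varepsilon^{1/6}<\min(r,1)$. Then*
$$\int\phi\,S_{zz}[w]\ge c\int\phi\,\frac{f^4}\varepsilon-C\varepsilon^{1/12}\mathcal K,\qquad\mathcal K=1+\int_{Z_{2r}}\Big(e[w]+\frac{g^2}{\varepsilon^3}\Big),$$
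*where $c=c(n,A)>0$ and $C=C(n,A,r,\phi)$.*

*Proof.* Put $\ell=\varepsilon^{1/6}$. Fix $s\in(-r,r)$ and let $D=\{|y|<2r\}\times(s,s+\ell)$. A star denotes reflection across $\{z=s\}$, so $w^*(y,z)=w(y,2s-z)$. On $D$ put
$$\psi=\min(w,w^*),\qquad G=|g|+|g^*| .$$
Define also
$$\alpha(s)=\int_{Z_{2r}\cap\{|z-s|<\sqrt\varepsilon\}}e[w],\qquad\beta(s)=\int_{Z_{2r}\cap\{|z-s|<\ell\}}\frac{g^2}{\varepsilon^3},\qquad m=\alpha+\sqrt\varepsilon\,(1+\beta).$$
Then $\int_DG^2\le2\varepsilon^3\beta(s)$, and Fubini's theorem gives
$$\int_{-r}^rm\,ds\le C\sqrt\varepsilon\,\mathcal K,\qquad\int_{-r}^r\beta\,ds\le2\ell\,\mathcal K.\tag{13}$$

**Step 1: a solution below both $w$ and $w^*$.** Both $w$ and $w^*$ are supersolutions in $D$ of
$$-\varepsilon^2\Delta v+F'(v)+G=0.\tag{14}$$
By Kato's inequality, $\psi$ is a weak supersolution. Choose $\lambda=\lambda(A)>0$ with $F'(-\lambda)\le-2A$. The constant $-\lambda$ is then a subsolution.

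Let $q$ solve $\varepsilon q'=-h(q)-\sqrt\varepsilon$ with $q(0)=1$ until it reaches $0$, and extend it by $0$. It vanishes on $[\sqrt\varepsilon,\infty)$. Set
$$v_0=\min(\psi,\,q(z-s)).$$
This function equals $w$ on the bottom of $D$ and $0$ on the top.

Let $b(x,\tau)=F'\big(\max(-\lambda,\min(\tau,\psi(x)))\big)$ and $B(x,\tau)=\int_0^\tau b(x,\tau')\,d\tau'$. Since $b$ is bounded, the functional
$$\int_D\Big(\frac\varepsilon2|\nabla v|^2+\frac{B(x,v)+Gv}\varepsilon\Big)$$
has a minimizer $v$ in $v_0+H^1_0(D)$.

Test its equation, and the inequality for $\psi$, with $(v-\psi)^+\in H^1_0(D)$. Subtracting gives $\int|\nabla(v-\psi)^+|^2\le0$, so $v\le\psi$. In the same way $v\ge-\lambda$. Hence $v$ solves (14). By Schauder theory, $v$ is $C^2$ up to the open top and bottom faces.

Since $B(x,\tau)=F(\tau)$ for $-\lambda\le\tau\le\psi(x)$, minimality gives
$$\int_De[v]\le\int_De[v_0]+\frac{1+\lambda}\varepsilon\int_DG\le\int_De[v_0]+C\sqrt\varepsilon\,(1+\beta).\tag{15}$$

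**Step 2: the normal stress of $v$ is small on average.** Define
$$\operatorname{exc}[v]=\frac\varepsilon2|\nabla_yv|^2+\frac{(\varepsilon v_z+h(v))^2}{2\varepsilon}=e[v]+\partial_z\Phi(v).$$
The function $\operatorname{exc}[v_0]$ vanishes for $z>s+\sqrt\varepsilon$. Almost everywhere else it equals one of
$$\operatorname{exc}[w]\le2e[w],\qquad\operatorname{exc}[w^*]\le2e[w^*],\qquad\operatorname{exc}[q(z-s)]\le\tfrac12 .$$
So $\int_D\operatorname{exc}[v_0]\le2\alpha+C\sqrt\varepsilon$.

The integrals of $\partial_z\Phi(v)$ and $\partial_z\Phi(v_0)$ over $D$ are equal and bounded, because the traces agree. Thus (15) yields
$$\int_D\operatorname{exc}[v]\le Cm,\qquad\int_De[v]\le C(1+m).$$

The vector $S[v]\mathbf e_z$ has horizontal part $-\varepsilon v_z\nabla_yv$ and vertical part
$$\frac\varepsilon2|\nabla_yv|^2+\frac{(h(v)+\varepsilon v_z)(h(v)-\varepsilon v_z)}{2\varepsilon}.$$
Therefore $|S[v]\mathbf e_z|\le C(\operatorname{exc}[v]\,e[v])^{1/2}$. By (14), its divergence is $-Gv_z/\varepsilon$.

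Apply the divergence theorem to $\phi(y,s)\big(1-\frac{z-s}\ell\big)S[v]\mathbf e_z$ on $D$. Only the bottom face contributes, and Cauchy–Schwarz gives
$$\Big|\int\phi(y,s)\,S_{zz}[v](y,s)\,dy\Big|\le C\Big(\frac{\sqrt m}\ell+\sqrt\beta\Big)\sqrt{1+m}.\tag{16}$$

**Step 3: comparison on the hyperplane.** On $\{z=s\}$ we have $v=w$ and $\nabla_yv=\nabla_yw$. Hence
$$S_{zz}[w]-S_{zz}[v]=\frac\varepsilon2(v_z^2-w_z^2)=\frac\varepsilon2\,\partial_z(w-v)\,\partial_z(w^*-v).\tag{17}$$
Both factors are nonnegative because $v\le\psi$. We now bound them from below.

Let $\Lambda=\max_{[-\lambda,1]}|F''|$. The function $k=w-v\ge0$ satisfies
$$-\varepsilon^2\Delta k+\Lambda k\ge f+g+G\ge f.$$
Fix $|y_0|<r$ with $f_0:=f(y_0,s)>0$. Let $B_\varrho(x_1)\subset D$ be the ball of radius $\varrho=\varepsilon f_0/(4A)\le\varepsilon/4$ that touches the bottom face at $(y_0,s)$. On this ball $f\ge f_0/2$. The barrier
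$$k_0=\frac{f_0}{4n+2\Lambda}\cdot\frac{\varrho^2-|x-x_1|^2}{\varepsilon^2}$$
vanishes on the boundary of the ball and satisfies $-\varepsilon^2\Delta k_0+\Lambda k_0\le f_0/2$.

By the maximum principle, $k\ge k_0$ on the ball. Since $k(y_0,s)=0$, it follows that $\partial_zk(y_0,s)\ge cf_0^2/\varepsilon$. The same argument applies to $w^*-v$, with $f^*$ in place of $f$. By (17),
$$S_{zz}[w]\ge S_{zz}[v]+cf^4/\varepsilon\quad\text{on }\{z=s,\ |y|<r\}.$$

Combining this with (16) gives
$$\int\phi\,\big(S_{zz}[w]-cf^4/\varepsilon\big)(y,s)\,dy\ge-C\Big(\frac{\sqrt m}\ell+\sqrt\beta\Big)\sqrt{1+m}.$$
This inequality no longer involves $v$. Integrate it in $s$. By (13), the error is at most $C(\varepsilon^{1/4}/\ell+\sqrt\ell)\mathcal K\le C\varepsilon^{1/12}\mathcal K$. ∎

**Corollary 4.** *There is $c>0$ such that $I-M\ge c\,\omega I$ holds $\mu$-almost everywhere.*

*Proof.* Fix a unit vector $\nu$ and take it as the $z$-direction. Apply Proposition 3 in small cylinders to
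$$w=u_i(\cdot,t),\qquad f=f_i(u),\qquad g=-\varepsilon^2\partial_tu_i .$$
The hypotheses follow from (3) and (6). Since $g^2/\varepsilon^3=\varepsilon|\partial_tu_i|^2$, the quantity $\mathcal K$ is bounded in $L^1_{\rm loc}(dt)$.

Sum over $i$ with weights $a_i$, using $R\ge0$ and the bound $\sum a_if_i^4\ge cP^4$ from (2). Integrate against a nonnegative cutoff in time and let $\varepsilon\to0$. This gives $\nu\cdot(I-M)\nu\ge c\,\omega$ almost everywhere. Now let $\nu$ range over a countable dense set. ∎

## 4. Clearing out

We apply Ilmanen's monotonicity argument [I] to a scalar solution lying below one phase.

**Lemma 5.** *For $0<\delta\le1/(2N)$ there are $\tau,\eta>0$ with the following property. Let $u:\overline{B_1}\times[0,3\tau]\to\Sigma$ be a smooth solution of (1) with*
$$\varepsilon\le\eta,\qquad\varepsilon|\nabla u(\cdot,0)|\le C_0,\qquad\int_{B_1}e_\varepsilon(\cdot,0)\le\eta .$$
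*Then for some $k$ we have $u_k>1-\delta$ on $B_{1/4}\times[\tau,3\tau]$.*

*Proof.* We take $\eta<1/(2n)$. Choose $k$ so that $u_k(\cdot,0)$ has mean at least $1/N$ on $B_{1/4}$. Let $v$ solve $Lv+F'(v)=0$ in $B_1$, with zero boundary values and
$$v(x,0)=\min\big(u_k(x,0),\,(1-|x|)/\varepsilon\big).$$
By (3) and comparison, $0\le v\le u_k$. The initial energy of $v$ is bounded, so
$$\sup_t\int_{B_1}e[v]+\iint\varepsilon v_t^2\le C.\tag{18}$$
Interior estimates give $\varepsilon|\nabla v|\le C$ on $B_{3/4}\times[0,3\tau]$.

Both $e^{-t/(2\varepsilon^2)}$ and $e^{(|x|^2-9/16)/(4\varepsilon)}$ are supersolutions of $L+\frac12$ on $B_{3/4}$. By Lemma 2 and the maximum principle, $\varepsilon|\nabla v|-h(v)$ is at most a constant times their sum. Hence
$$\xi[v]^+\le\frac C\varepsilon\big(e^{-t/(2\varepsilon^2)}+e^{-1/(16\varepsilon)}\big)\quad\text{on }B_{1/2}.\tag{19}$$

Fix $(x_0,s)\in B_{1/4}\times[\tau,3\tau]$. For $t\le s$ put
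$$\vartheta=s+\varepsilon^2-t,\qquad\rho=(4\pi\vartheta)^{-(n-1)/2}e^{-|x-x_0|^2/(4\vartheta)},\qquad\phi=\zeta^2\rho,$$
where $\zeta\in C_c^\infty(B_{1/2};[0,1])$ equals $1$ on $B_{3/8}$. The scalar versions of (7) give
$$\begin{aligned}\frac d{dt}\int\phi\,e[v]&=\int\Big(\phi_te[v]+S[v]:\nabla^2\phi-\varepsilon\phi v_t^2-2\varepsilon v_t\nabla v\cdot\nabla\phi\Big)\\&\le\int_{\{\phi>0\}}\Big(\phi_te[v]+S[v]:\nabla^2\phi+\varepsilon\frac{(\nabla v\cdot\nabla\phi)^2}\phi\Big).\end{aligned}$$

We have $\rho_t+\Delta\rho=-\rho/(2\vartheta)$ and $\nabla^2\log\rho=-I/(2\vartheta)$. So on $B_{3/8}$ the last integrand equals $\rho\,\xi[v]/(2\vartheta)$. Elsewhere $|x-x_0|\ge1/8$, and the integrand is at most $Ce[v]$.

Integrate over $(0,s)$, using (18), (19) and $\int\rho\,dx=\sqrt{4\pi\vartheta}$. We obtain
$$\int\phi\,e[v]\Big|_{t=s}\le C\eta\,\tau^{-(n-1)/2}+C\tau+C(\tau)\varepsilon.\tag{20}$$

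Suppose $v(x_0,s)\in[\delta,1-\delta]$. The gradient bound gives $F(v)\ge c\delta^2$ on a ball of radius $c\delta\varepsilon$ about $x_0$, where $\rho\ge c\varepsilon^{1-n}$. The left side of (20) is then at least some $c(\delta)>0$. This is impossible if we choose $\tau$ small and then $\eta$ small. By connectedness, either $v>1-\delta$ or $v<\delta$ throughout $B_{1/4}\times[\tau,3\tau]$.

It remains to exclude the second case. On $[0,1]$ we have $s^2/6\le\Phi(s)\le s^2/2$. The mean of $\Phi(v)$ on $B_{1/4}$ is therefore at least $1/(6N^2)$ at time $0$. In the second case it would be at most $1/(8N^2)$ at time $\tau$. But by (10) and (18) this mean changes by at most $C\sqrt\tau$, a contradiction for small $\tau$. Hence $u_k\ge v>1-\delta$. ∎

**Corollary 6.** *For a.e. $t$, $\mu_t$ is concentrated on a set of locally finite $\mathcal H^{n-1}$ measure.*

*Proof.* Fix $\delta\le 1/(2N)$ so small that $u_k>1-\delta$ implies $d(u)\le(2C_1)^{-2}$. Let $K\subset\Omega$ be compact, $t\in(0,T)$, and $r$ small in terms of $K$ and $t$. We claim that
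$$\mu_{t-2\tau r^2}(\overline{B_r(x)})\ge\eta r^{n-1}\quad\text{whenever }x\in K,\ (x,t)\in\operatorname{spt}\mu .$$

Otherwise the rescaled Lemma 5 applies for all small $\varepsilon$. It gives $e_\varepsilon d^{-1/2}\ge2C_1e_\varepsilon$ on $B_{r/4}(x)\times(t-\tau r^2,t+\tau r^2)$. Lemma 1 then shows that $\mu$ vanishes on this neighbourhood of $(x,t)$, a contradiction.

A maximal $3r$-separated set of such points $x$ therefore has at most $\mathcal E/(\eta r^{n-1})$ elements. Letting $r\to0$ shows that $\{x\in K:(x,t)\in\operatorname{spt}\mu\}$ has finite $\mathcal H^{n-1}$ measure. By Fubini's theorem, for a.e. $t$ the measure $\mu_t$ is concentrated on the time slice of $\operatorname{spt}\mu$. ∎

## 5. Equipartition and motion

We use two published theorems.

- **De Philippis–Rindler** [DR]. Let $\kappa\ge0$ be a Radon measure on an open subset of $\mathbb R^n$, singular with respect to Lebesgue measure. If $A\in L^1_{\rm loc}(\kappa;\mathbb R^{n\times n})$ and $\operatorname{div}(A\kappa)$ is a Radon measure, then $\det A=0$ holds $\kappa$-a.e. This is their Theorem 1.1 for the operator $(A,b)\mapsto\operatorname{div}A-b$. It is applied to the planar Allen–Cahn stress in [DFWW].
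- **Allard** [A1, 5.5]. An $(n-1)$-varifold with locally bounded first variation, whose weight has positive upper $(n-1)$-density almost everywhere, is rectifiable.

### Proof of part 2

By (12), Corollary 6 and the first theorem,
$$\det(I-M)=0\quad\mu\text{-a.e.}\tag{21}$$
Corollary 4 now forces $\omega=0$. By (4) and (5),
$$\frac{P+R}\varepsilon\le C\delta\,e_\varepsilon d^{-1/2}+C_\delta\frac{P^4}\varepsilon .$$
Apply Lemma 1 and let $\varepsilon\to0$, then $\delta\to0$. We conclude that $(P+R)/\varepsilon\to0$ in $L^1_{\rm loc}(\Omega_T)$.

Next apply Lemma 2 with $w=u_i$ and $f=f_i(u)$. Locally $f\ge0$ and $f+\varepsilon^2|\nabla^2f|\le C$, so Taylor's formula gives $\varepsilon^2|\nabla f|^2\le Cf$. Hence, in distributions,
$$\tfrac12L\big((Q^+)^2\big)+\tfrac14(Q^+)^2\le(\varepsilon|\nabla f|+f)^2\le CP .$$
To justify this, approximate $(Q^+)^2$ by smooth convex functions of $Q$ that vanish near $(-\infty,0]$.

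Testing with $\phi/\varepsilon$, for $0\le\phi\in C_c^\infty(\Omega_T)$, gives
$$\iint\phi\,\frac{(Q^+)^2}\varepsilon\le C\iint\phi\,\frac P\varepsilon+C_\phi\varepsilon\to0 .$$
Since $\xi[u_i]^+\le Q^+|\nabla u_i|$, Cauchy–Schwarz shows that $\xi[u_i]^+\to0$ in $L^1_{\rm loc}$.

By (9), the nonnegative functions $\sum_ia_i\xi[u_i]^-$ now converge weakly to $(1-\operatorname{tr}M)\mu$. So $\operatorname{tr}M\le1$. On the other hand, $M\ge0$ has the eigenvalue $1$ by (21). Therefore
$$M=\nu\otimes\nu\quad\text{for a measurable unit vector field }\nu.\tag{22}$$
In particular $\operatorname{tr}M=1$, so $\xi[u_i]^-\to0$ in $L^1_{\rm loc}$. ∎

### Proof of part 3

For a.e. $t$, consider the varifold with weight $\mu_t$ and planes $\nu^\perp$. By (12) and (22), its first variation is $-H\mu_t$.

By Corollary 6, $\mu_t$ lives on a set of locally finite $\mathcal H^{n-1}$ measure. Its upper density is therefore positive $\mu_t$-a.e. [AFP, Theorem 2.56]. By Allard's theorem the varifold is rectifiable, with normal $\nu$ and mean curvature $H$.

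By (8), $|\int H\cdot X\,d\mu|^2\le C\int(\nu\cdot X)^2d\mu$ for continuous $X$ supported in a fixed compact set. By density, this extends locally to $X\in L^2(\mu)$. Taking $X$ tangential shows that $H$ is normal.

By (7),
$$\int\phi\,e_\varepsilon\Big|_{t_1}^{t_2}=\int_{t_1}^{t_2}\!\!\int\big(e_\varepsilon\partial_t\phi+\nabla\phi\cdot J_\varepsilon-\varepsilon\phi|\partial_tu|^2\big).$$
All terms except the last converge to the corresponding terms in Brakke's inequality. For the term with $J_\varepsilon$, note that a time interval of length $\delta$ contributes only $O(\sqrt\delta)$, so nothing concentrates at $t_1$ or $t_2$.

For the last term, (8) gives $\varepsilon|\partial_tu|^2\ge2J_\varepsilon\cdot X-X\cdot M_\varepsilon X$. So for $X\in C_c(\Omega\times(t_1,t_2);\mathbb R^n)$,
$$\liminf_{\varepsilon\to0}\int_{t_1}^{t_2}\!\!\int\varepsilon\phi|\partial_tu|^2\ge\int\phi\,(2H\cdot X-|X|^2)\,d\mu .$$
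Letting $X\to H$ in $L^2(\phi\mu)$ on $\Omega\times(t_1,t_2)$ completes the proof. ∎

### Proof of part 5

The corresponding identity for the Kim–Tonegawa flow is due to Stuvard and Tonegawa [ST].

By (7), the space-time divergence of $(H,1)\mu$ is a Radon measure. Let $\psi$ be a local defining function of a $C^1$ hypersurface in $\Omega_T$. Test this divergence with $\phi\,\delta\arctan(\psi/\delta)$, where $\phi\in C_c^1$, and let $\delta\to0$. Dominated convergence gives
$$\int_{\{\psi=0\}}\phi\,(H,1)\cdot\nabla_{x,t}\psi\,d\mu=0 .$$
So $(H,1)$ is tangent to the hypersurface at $\mu$-almost every point of it.

By De Giorgi's structure theorem, $\nabla_{x,t}\chi_i$ is carried by countably many such hypersurfaces and is normal to them. With (11), this gives $(H,1)\cdot\nabla_{x,t}\chi_i=0$. ∎

## 6. Quantization

We prove part 4 by showing that, after a blow-up, most normal lines carry energy close to $\theta$.

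**Step 1: blow-up.** Fix a ball $B\Subset\Omega$. By part 2 we may assume that $\int_B\mathcal D_\varepsilon(\cdot,t)\to0$ for a.e. $t$. By Lemma 1 and Fatou's lemma, for a.e. $t$ there is a further subsequence along which $(|J_\varepsilon|+e_\varepsilon d^{-1/2})(\cdot,t)\,dx$ converges weakly on $B$ to a finite measure $\kappa$. Fix such a time $t$ at which $\mu_t$ is rectifiable.

At $\mu_t$-a.e. $x_0\in B$ the following hold [AFP, §§2.9, 2.11, 3.7]:

- $\mu_t$ has an approximate tangent plane, say $\{z=0\}$, with multiplicity $\theta\in(0,\infty)$;
- $\kappa(B_r(x_0))=O(r^{n-1})$;
- the blow-ups of $\sum_i\chi_ip_i$ converge in $L^1_{\rm loc}$ to a map $\bar u$, equal to a vertex $p_{i^-}$ for $z<0$ and to a vertex $p_{i^+}$ for $z>0$.

Rescale about $x_0$ by radii $r_j\to0$ and take a diagonal sequence. We obtain maps $u^j$ on $Z_3$ with parameters $\varepsilon_j\to0$. They satisfy the spatial bounds in (6), and
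$$e_j\,dx\rightharpoonup\theta\,\mathcal H^{n-1}\llcorner\{z=0\},\qquad\int_{Z_3}e_j\,d(u^j)^{-1/2}\le C,$$
$$\int_{Z_3}\big(\mathcal D_j+|\operatorname{div}S_j|+|u^j-\bar u|\big)\to0 .$$
For the divergence term, note that it scales like $r_j^{2-n}\kappa(B_{Cr_j}(x_0))=O(r_j)$.

Test $\operatorname{div}S_j$ with $z\phi\,\mathbf e_z$, where $0\le\phi\in C_c^\infty(Z_3)$ equals $1$ on $Z_2$. Since the energy concentrates on $\{z=0\}$, we get $\int\phi\,(S_j)_{zz}\to0$. By (9), $(S_j)_{zz}=\varepsilon_j|\nabla_yu^j|^2+O(\mathcal D_j)$. Hence
$$\int_{Z_2}\varepsilon_j|\nabla_yu^j|^2\to0.\tag{23}$$

**Step 2: the energy on vertical lines converges in measure.** This step is a form of Allard's constancy lemma [A2]. Take $\zeta\in C_c^\infty((-2,2);[0,1])$ equal to $1$ on $[-1,1]$, and set
$$\theta_j(y)=\int\zeta(z)\,e_j(y,z)\,dz .$$
Then $\theta_j\to\theta$ in distributions.

By (23), every entry of $M_j$ except $(M_j)_{zz}$ tends to $0$ in $L^1(Z_2)$. Integrate the horizontal components of $\nabla e_j=\operatorname{div}S_j+\operatorname{div}M_j$ against $\zeta$. This gives
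$$\nabla\theta_j=\operatorname{div}X_j+Y_j,\qquad X_j,Y_j\to0\ \text{ in }L^1(\{|y|<2\}).$$

Let $\psi\in C_c^\infty(\{|y|<2\})$ equal $1$ on $\{|y|<1\}$. Using the Newtonian potential in $\mathbb R^{n-1}$, put
$$g_j=\Delta^{-1}\operatorname{div}\operatorname{div}(\psi X_j)+\Delta^{-1}\operatorname{div}(\psi Y_j).$$
Then $g_j\to0$ in distributions. Also $g_j\to0$ locally in measure: the first term obeys the Calderón–Zygmund weak-$L^1$ estimate, and the second has a locally integrable kernel.

The functions $\theta_j-g_j$ are harmonic in $\{|y|<1\}$ and converge to $\theta$ in distributions, hence locally uniformly. So $\theta_j\to\theta$ in measure on $\{|y|<1/2\}$.

**Step 3: a good line.** By Steps 1 and 2 and Chebyshev's inequality, we can choose points $y_j$ as follows. Put $U^j(s)=u^j(y_j,\varepsilon_js)$ for $|s|<2/\varepsilon_j$, and $\bar e_j=\frac12|(U^j)'|^2+W(U^j)$. Then
$$\int\bar e_j\to\theta,\qquad\int_{|\varepsilon_js|>1/2}\bar e_j\to0,\qquad\int\bar e_j\,d(U^j)^{-1/2}\le C,\tag{24}$$
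$$\int\Big(P(U^j)+\sum_i\Big||(U_i^j)'|^2-h(U^j_i)^2\Big|\Big)\to0,\tag{25}$$
and $u^j(y_j,\cdot)\to\bar u$ in $L^1(-2,2)$.

The maps $U^j$ are bounded in $C^2$. So any translates $U^j(s_j+\cdot)$ with $|s_j|\le1/\varepsilon_j$ have a subsequence converging in $C^1_{\rm loc}$ to some $U:\mathbb R\to\Sigma$. By (25), $P(U)=0$ and $|U_i'|=h(U_i)$ for each $i$.

By Gronwall's inequality, a component of $U$ that takes the value $0$ or $1$ is constant. Since $P(U)=0$, either $U$ is a vertex, or exactly two components $U_k,U_l$ are nonzero. In the second case $U_l'=\pm h(U_l)$ with a fixed sign, so $U$ traverses the edge between $p_k$ and $p_l$. We call such a limit a *front*. Since $R=0$ on the edges, its energy is
$$(a_k+a_l)\int_0^1h=\sigma_{kl}.$$

**Step 4: counting fronts.** Passing to subsequences, select successively centres $s_j^1,\dots,s_j^m\in[-1/\varepsilon_j,1/\varepsilon_j]$ whose mutual distances tend to infinity and whose translates converge to fronts. Each front uses energy at least $\min\sigma_{kl}$, so the selection stops. Label the centres in increasing order. By (24), $\limsup_j|\varepsilon_js_j^l|\le1/2$.

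Since the selection has stopped, for each small $\delta>0$ there is $\ell$ with the following property. For all large $j$, we have $d(U^j)<\delta$ at every point of $[-1/\varepsilon_j,1/\varepsilon_j]$ at distance at least $\ell$ from all centres. Otherwise a diagonal argument would produce another front.

On each of the resulting gaps, $U^j$ stays near a single vertex. So the fronts form a chain $p_{i_0}\to p_{i_1}\to\dots\to p_{i_m}$. The $L^1$ convergence to $\bar u$ gives $i_0=i^-$ and $i_m=i^+$.

By the last bound in (24), the gaps carry energy at most $C\sqrt\delta$. Therefore
$$\sum_{l=1}^m\sigma_{i_{l-1}i_l}\le\theta\le\sum_{l=1}^m\sigma_{i_{l-1}i_l}+C\sqrt\delta .$$
Let $\delta\to0$. Since $\theta>0$, we have $m\ge1$. This proves part 4 and completes the proof of the theorem. ∎
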